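\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\RS}{\mathrm{RS}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\title{Periodic Reeb flows on the standard contact sphere are perfect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that if all Reeb orbits of a contact form on the standard
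  $(2n-1)$-sphere are closed, then the points of any given period form
  an integral homology sphere, the form is dynamically convex, and the
  Gutt--Hutchings capacities list the whole action spectrum with
  multiplicity. This removes the convexity hypothesis from results of
  Mazzucchelli--Radeschi and Ginzburg--G\"urel--Mazzucchelli. Under a
  non-resonance condition, which holds whenever all isotropy groups
  have odd order, the spectrum, indices, capacities and volume are
  those of an ellipsoid. We also show that a pseudo-free Reeb flow has
  at most $n+1$ exceptional orbits. The main step is the construction
  of Hamiltonians of arbitrarily large slope with a single periodic
  orbit.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Besse contact forms}

\subsubsection{}
\label{sec:setup}

Let $n \ge 2$, and let $W \subset \bR^{2n}$ be a compact star-shaped
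domain whose boundary $Y$ is smooth and transverse to the radial
vector field. The restriction
\[ \alpha \coloneqq \frac12 \sum_{j=1}^n (x_j\,dy_j - y_j\,dx_j)\Big|_Y \]
is a contact form, and every contact form for the standard co-oriented
contact structure on $S^{2n-1}$ arises in this way. It is called {\it
  Besse} if all orbits of its Reeb flow $\Phi^t$ are closed. By a
theorem of Wadsley \cite{Wa} the flow is then periodic.

Throughout, $\alpha$ is Besse and scaled so that the minimal common
period is $1$. The Reeb flow is therefore an effective, locally free
action of $S^1 = \bR/\bZ$. The orders of its stabilizer groups,
including $1$, are the {\it isotropy orders}. We study the {\it
  strata}
\[ Y_T \coloneqq \{z \in Y : \Phi^T(z) = z\}, \qquad T > 0, \]
and call $T$ a {\it period} if $Y_T \neq \emptyset$. The basic
invariants are:
\begin{itemize}
\item the dimension $2d(N) - 1$ of each component $N \subset Y_T$;
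\item its {\it index} $\mu(N) \coloneqq \mu_{\RS}(N) - d(N) + 1$,
  where $\mu_{\RS}(N)$ is the Robbin--Salamon index \cite{RS} of the
  linearized flow over $[0,T]$ at a point of $N$;
\item the Gutt--Hutchings capacities $c_1(W) \le c_2(W) \le \cdots$
  \cite{GH};
\item the volume $\vol(Y) \coloneqq \int_Y \alpha \wedge (d\alpha)^{n-1}$.
\end{itemize}
When $N$ is a circle, $\mu(N)$ is the Conley--Zehnder index, and in
general it is the lower semi-continuous extension of that index. The
form $\alpha$ is {\it dynamically convex} if $\mu(N) \ge n+1$ for all
$T$ and $N$.

\subsubsection{}
\label{sec:ellipsoids}

The model examples are the rational ellipsoids
$\{\sum_j \pi w_j |z_j|^2 \le 1\} \subset \bC^n$, for positive integers
$w_1, \ldots, w_n$ with no common factor. Each non-empty $Y_T$ is a
linear sphere, with
\[ d(Y_T) = \#\{j : w_j T \in \bZ\}, \qquad \mu(Y_T) = 1 - n + 2\sum_j \lceil w_j T\rceil, \]
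and $\vol(Y) = \prod_j w_j^{-1}$. The capacities are the periods in
increasing order, with $T$ repeated $d(Y_T)$ times.

\subsubsection{}

Little of this structure is forced by topology. For odd $n \ge 3$ and
$k > 1$ with $k \equiv \pm 1 \bmod 8$, the link of the singularity
$z_0^k + z_1^2 + \cdots + z_n^2 = 0$ is diffeomorphic to $S^{2n-1}$ and
has a natural periodic Reeb flow, see e.g. \cite{KvK}. One of its
strata is the unit tangent bundle of $S^{n-1}$, whose homology has
$2$-torsion. In another direction, call a locally free circle action
{\it pseudo-free} if it is free away from finitely many {\it
  exceptional} orbits. A linear pseudo-free action on $S^{2n-1}$ has
at most $n$ exceptional orbits, but Montgomery and Yang \cite{MY}
construct smooth ones on homotopy $7$-spheres with arbitrarily many.

The question addressed in this paper is how much of
\S\ref{sec:ellipsoids} is forced by the standard contact structure.

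\subsection{The main theorem and its consequences}

\subsubsection{}
\label{thm:main}

\begin{theorem}
  Let $\alpha$ be a Besse contact form on the standard contact sphere.
  \begin{enumerate}[label=(\roman*)]
  \item For every period $T$, the stratum $Y_T$ is an integral
    homology sphere. In particular it is connected.
  \end{enumerate}
  Write $d(T) \coloneqq d(Y_T)$ for periods, $d(T) \coloneqq 0$
  otherwise, and $I(T) \coloneqq \sum_{0 < S \le T} d(S)$.
  \begin{enumerate}[resume,label=(\roman*)]
  \item For every period $T$,
    \[ \mu(Y_T) = n + 1 + 2\big(I(T) - d(T)\big). \]
    In particular $\alpha$ is dynamically convex.
  \item For every $k \ge 1$,
    \[ c_k(W) = \min\{T : I(T) \ge k\}. \]
  \end{enumerate}
\end{theorem}

So every period $T$ occurs among the capacities exactly $d(T)$ times.
The reason is that no cancellation occurs between the strata in
positive $S^1$-equivariant symplectic homology over $\bQ$, and this is
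what we mean by {\it perfect}.

\subsubsection{}

When $Y$ is a convex hypersurface of positive curvature, part (i), and
part (iii) for the Ekeland--Hofer spectral invariants, are the main
results of Mazzucchelli and Radeschi \cite{MR}. Their proof uses
Clarke's dual action functional, which requires convexity. For $n = 2$
the Besse forms on the sphere are known to be ellipsoids; see
\cite{MR} and the references there.

Ginzburg, G\"urel and Mazzucchelli \cite{GGM} show that a convex
contact sphere is Besse if and only if $n$ consecutive spectral
invariants coincide. Without convexity, they prove one implication:
if the action spectrum is discrete and $n$ consecutive Ekeland--Hofer
capacities coincide, then the flow is Besse. For star-shaped domains
these capacities agree with the $c_k$ \cite{GR}, and
Theorem~\ref{thm:main} supplies the converse. Indeed $d(1) = n$, so
\[ c_{I(1)-n+1}(W) = \cdots = c_{I(1)}(W) = 1. \]
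Moreover $c_1(W) = c_n(W)$ exactly when the action is free.

Other constraints are available without convexity. The mean Euler
characteristic \cite{FSvK} gives one numerical relation among the
strata. For the flows at infinity of K\"ahler orbifold
compactifications of $\bC^n$, symplectic homology is used by Li and
Zhou \cite{LZ} to find the minimal index, and by Gathercole and
Simeonov \cite{GS} to study the Fano index. We assume no complex
structure.

\subsubsection{}
\label{def:virtual-weights}

Since $Y_{j/k} = Y_{1/k}$ for coprime $j$ and $k$, and this set is
empty for large $k$, M\"obius inversion justifies the following.

\begin{definition}
  The {\it virtual multiplicities} of $\alpha$ are the unique integers
  $(n_w)_{w \ge 1}$, almost all zero, such that
  \begin{equation} \label{eq:virtual}
    d(T) = \sum_{w :\, wT \in \bZ} n_w \qquad \text{for all } T > 0.
  \end{equation}
\end{definition}

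Thus $\sum_w n_w = n$ and $I(T) = \sum_w n_w \lfloor wT \rfloor$. For
an ellipsoid, $n_w$ is the number of $j$ with $w_j = w$.

\subsubsection{}
\label{thm:ellipsoid}

\begin{theorem}
  Let $\alpha$ be as in Theorem~\ref{thm:main}. Then
  \[ \vol(Y) = \prod_w w^{-n_w}. \]
  Suppose moreover that no two distinct isotropy orders add up to the
  largest one; for instance, all isotropy orders could be odd. Then
  $n_w \ge 0$ for all $w$. Hence there is a rational ellipsoid with the
  same periods, dimensions of strata, indices, capacities and volume
  as $Y$.
\end{theorem}

In the latter situation, the minimal period $T_{\min}$ satisfies the
sharp systolic inequality $T_{\min}^n \le \vol(Y)$, with equality only
for free actions. For general contact forms on the sphere this
inequality fails \cite{ABHS}, even for convex ones \cite{HO}.

\subsubsection{}
\label{thm:pseudo-free}

\begin{theorem}
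  A pseudo-free Reeb flow on the standard contact sphere $S^{2n-1}$
  has at most $n+1$ exceptional orbits. It has at most $n$ if their
  orders are all odd.
\end{theorem}

Theorems~\ref{thm:ellipsoid} and \ref{thm:pseudo-free} fall short of
the best conceivable statement. We do not prove that $n_w \ge 0$ in
the presence of resonances, and in particular we do not exclude $n+1$
exceptional orbits; see \S\ref{rem:limits}. We also do not address
whether $Y$ is strictly contactomorphic to an ellipsoid.

\subsection{Strategy and ingredients}

\subsubsection{}

We view the periods as walls in the half-line of slopes $T$. To each
chamber is attached a Floer homology group $\HF(T)$, and the change
across a wall is the homology of the corresponding stratum
(\S\ref{sec:floer}). Theorem~\ref{thm:main} follows once we know that
$\HF(T) \cong \bZ$ in every chamber.

First we treat the chambers just above an integer $k$
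(\S\ref{sec:one-orbit}). There, the relevant Hamiltonian
diffeomorphism is a small flow composed with a compactly supported
map, the $k$-th power of a fibered Dehn twist; cf. \cite{Ul}. In
$\bR^{2n}$ the twist can be shrunk into a ball which the small flow
displaces, and then only one fixed point is left.

\subsubsection{}

Next, for each prime $p$, every chamber contains a slope $T$ such that
some $p^j T$ lies in one of these special chambers. The Smith
inequality of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ} then
bounds $\HF(T)$ modulo $p$ (\S\ref{sec:all-chambers}). This works for
every prime, whether or not it divides an isotropy order, so the
conclusion is integral. The idea of using this inequality to show that
filtered symplectic homology is one-dimensional is due to \c{C}ineli,
Ginzburg and G\"urel \cite{CGG}, who apply it to flows with finitely
many simple closed orbits.

Finally, in \S\ref{sec:weights}, we compare the index formula of
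Theorem~\ref{thm:main} with the isotropy representations. A classical
lemma on sawtooth functions recovers the odd part of each
representation, which is enough for Theorems~\ref{thm:ellipsoid} and
\ref{thm:pseudo-free}.

\section{The Floer-theoretic setup}

\subsection{Indices}

\subsubsection{}

Let $h\colon \bR^{2n} \to \bR$ be the function which is positively
homogeneous of degree two and equal to $1$ on $Y$. It is smooth with
bounded Hessian on $\bR^{2n} \setminus \{0\}$. We choose signs so that
its Hamiltonian flow extends the Reeb flow, and we denote this flow by
$\Phi^t$ as well. It commutes with dilations, so $\Phi^1 = \id$.

The linearized flow is a circle action on the symplectic vector bundle
$E \coloneqq T\bR^{2n}|_Y$. This bundle is the sum of the contact
distribution and a plane bundle framed by the radial and Reeb vector
fields. The framing is global and invariant, so Robbin--Salamon indices
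may be computed on $E$. Fix an invariant compatible complex structure
on $E$, which makes the action unitary. For $z \in Y_T$, write the
eigenvalues of $d\Phi^T(z)$ as
\[ e^{2\pi i \theta_j(z,T)}, \qquad 0 \le \theta_j(z,T) < 1, \quad j = 1, \ldots, n. \]
If $z$ lies in the component $N$, exactly $d(N)$ of the
$\theta_j(z,T)$ vanish.

\subsubsection{}
\label{lem:index}

\begin{lemma}
  There is an integer $a$ such that, for every component
  $N \subset Y_T$ and every $z \in N$, the number
  $aT - \sum_j \theta_j(z,T)$ is an integer and
  \[ \mu(N) = n + 1 + 2\Big(aT - \sum_j \theta_j(z,T) - d(N)\Big). \]
  In particular $\mu(N) \equiv n+1 \bmod 2$.
\end{lemma}

\begin{proof}
  Since $E$ is trivial, its dual determinant line has a unit section
  $\Omega$. The derivative of $\Omega$ along the flow is
  $2\pi i g\,\Omega$ for a real function $g$. The average
  $\int_0^1 g \circ \Phi^t\,dt$ is continuous and integer-valued, so it
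  is a constant $a$. The function
  $b \coloneqq \int_0^1 t\,(g - a) \circ \Phi^t\,dt$ has derivative
  $g - a$ along the flow. Replacing $\Omega$ by $e^{-2\pi i b}\Omega$,
  we may assume $(\Phi^t)^*\Omega = e^{2\pi i a t}\Omega$.

  Along the $T$-periodic orbit of $z$, choose a unitary trivialization
  of $E$ in which $\Omega$ is standard. As $Y$ is simply connected, it
  extends over a capping disc, so it computes $\mu_{\RS}$. The
  linearized flow becomes a path in $U(n)$ with determinant
  $e^{2\pi i a t}$. Up to conjugation and homotopy with fixed ends, this
  is a diagonal path which rotates the $j$-th line by
  $2\pi\tilde\theta_j$, where
  $\tilde\theta_j \equiv \theta_j(z,T) \bmod \bZ$ and
  $\sum_j \tilde\theta_j = aT$. Therefore
  \[ \mu_{\RS}(N) = \sum_j \big(\lfloor \tilde\theta_j \rfloor + \lceil \tilde\theta_j \rceil\big) = 2\sum_j \lfloor \tilde\theta_j \rfloor + n - d(N), \]
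  and $\sum_j \lfloor \tilde\theta_j \rfloor = aT - \sum_j \theta_j(z,T)$.
\end{proof}

\subsection{Walls and chambers}
\label{sec:floer}

\subsubsection{}

Let $m$ be the largest isotropy order. The periods form a discrete
subset of $(0,\infty)$ with minimum $1/m$. A positive integer multiple
of a period is a period, and $T > 0$ is a period if and only if $T+1$
is. A {\it chamber} is a component of the complement of the set of
periods. In particular, $(k, k + 1/m)$ is a chamber for each integer
$k \ge 0$.

The rest of this subsection states the results from Floer theory that
we use.

\subsubsection{}
\label{sec:HF}

A smooth time-periodic Hamiltonian on $\bR^{2n}$ has {\it slope} $T$ if
it equals $Th$ outside a compact set. Suppose $T$ lies in a chamber and
the $1$-periodic orbits are non-degenerate. Then the Floer complex is a
finitely generated free complex of abelian groups, with one generator
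for each $1$-periodic orbit, graded by the Conley--Zehnder index. Its
homology $\HF(T)$ depends only on the chamber containing $T$, and is
the symplectic homology of $W$ in action less than $T$ \cite{Vi}. In
the first chamber,
\begin{equation} \label{eq:first-chamber}
  \HF_j(T) \cong H_{j+n}(W, Y) = \begin{cases} \bZ & j = n \\ 0 & j \neq n \end{cases} \qquad (0 < T < 1/m).
\end{equation}
We write $\HF(T; \bF)$ for the version with coefficients in a field
$\bF$.

\subsubsection{}
\label{sec:wall-crossing}

Let $T$ be a period, and let $T_- < T < T_+$ lie in the two adjacent
chambers. Since the flow is a circle action, $Y_T$ is a Morse--Bott
family of orbits, and there is a long exact sequence
\begin{equation} \label{eq:wall-crossing}
  \cdots \to \HF_j(T_-) \to \HF_j(T_+) \to \bigoplus_{N} H_{j - \mu(N)}(N; o_N) \to \HF_{j-1}(T_-) \to \cdots
\end{equation}
with coefficients in $\bZ$ or in a field \cite{CFHW, Po, BO, KvK}. Here
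$N$ runs over the components of $Y_T$, and $o_N$ is a rank-one local
system with monodromy $\pm 1$. If $N$ is a circle, then $o_N$ is
trivial unless the orbit is {\it bad}, meaning that its index and the
index of the underlying simple orbit have different parities.

\subsubsection{}
\label{sec:capacities}

Let $\CH(T)$ be the positive $S^1$-equivariant symplectic homology of
$W$ over $\bQ$ in action less than $T$. It vanishes in the first
chamber. When the $o_N$ are trivial, it satisfies the analogue of
\eqref{eq:wall-crossing} with third term
$\bigoplus_N H_{j-\mu(N)}(N/S^1; \bQ)$ \cite{KvK}. The direct limit
$\CH(\infty)$ is one-dimensional in the degrees $n - 1 + 2k$ for
$k \ge 1$ and zero otherwise, and
\[ c_k(W) = \inf\big\{T : \CH_{n-1+2k}(T) \to \CH_{n-1+2k}(\infty) \text{ is non-zero}\big\}, \]
see \cite{GH}.

\subsubsection{}
\label{thm:smith}

\begin{theorem}[Smith inequality \cite{Se, SZ}]
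  Let $p$ be a prime, and suppose $pT$ is not a period. Then
  \[ \dim \HF(T; \bF_p) \le \dim \HF(pT; \bF_p). \]
\end{theorem}

Both dimensions are summed over all degrees. This is the inequality
between the Floer homology of a Hamiltonian of slope $T$ and that of
its $p$-th iterate, due to Seidel for $p = 2$ and to Shelukhin and Zhao
in general. See \cite{CGG} for the formulation in terms of filtered
symplectic homology.\footnote{To pass from the action-filtered
  inequality for compactly supported Hamiltonians, flatten the
  Hamiltonian to a constant just outside $\{h \le R\}$. The new orbits
  of the Hamiltonian and of its $p$-th iterate have actions $(S-T)R$
  and $(S - pT)R$ up to bounded error, where $S$ is zero or a period
  smaller than the slope. For large $R$ they leave any fixed action
  window.}

\section{Perfection via wall-crossing}

\subsection{Hamiltonians with one periodic orbit}
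\label{sec:one-orbit}

\subsubsection{}
\label{prop:one-orbit}

\begin{proposition}
  Let $k \ge 0$ be an integer. For all sufficiently small
  $\epsilon > 0$, there is a Hamiltonian of slope $k + \epsilon$ with
  exactly one $1$-periodic orbit, and this orbit is non-degenerate.
  Consequently $\dim \HF(T; \bF) = 1$ for all $T \in (k, k+1/m)$ and all
  fields $\bF$.
\end{proposition}

\begin{proof}
  Choose $c > 0$ with $c|z|^2 \le h(z)$, and a non-decreasing cutoff
  function $\chi$ of $|z|$ which is $0$ near the origin and $1$ near
  infinity. Set
  \[ H \coloneqq (1 - \chi)\, c|z|^2 + \chi h. \]
  This function is smooth with bounded Hessian. Its radial derivative
  is positive away from the origin, so the origin is its only critical
  point. Let $\phi^t$ be its flow. The non-constant periodic orbits of
  a Lipschitz vector field have periods bounded away from zero
  \cite{Yo}. Hence, for small $\epsilon \in (0, 1/m)$, the only fixed
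  point of
  \[ \psi \coloneqq \phi^\epsilon \]
  is the origin. It is non-degenerate, because $\psi$ is a small
  non-trivial rotation near it.

  For large $R$, the flows $\phi^t$ and $\Phi^t$ agree on the invariant
  set $\{h \ge R\}$. Since $\Phi^k = \id$, the symplectomorphism
  $\tau \coloneqq \phi^k$ has compact support. Setting
  $T \coloneqq k + \epsilon$, we have $\phi^T = \psi\tau$.

  \subsubsection{}

  Now we move the support of $\tau$. Choose a small closed ball $B$
  with $\psi(B) \cap B = \emptyset$; in particular $0 \notin B$. Choose
  a smooth path of maps
  \[ A_s(z) = r_s z + z_s, \qquad r_s > 0, \quad s \in [0,1], \]
  constant in $s$ near both ends, such that $A_0 = \id$ and $A_1$ sends
  the support of $\tau$ into the interior of $B$. Each $A_s$ rescales
  the symplectic form by a constant, so
  $\tau_s \coloneqq A_s \tau A_s^{-1}$ is symplectic. The isotopy
  $\tau^{-1}\tau_s$ starts at the identity and is supported in a fixed
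  compact set. It is generated by a Hamiltonian $K_s$, which we may
  take to be compactly supported because the complement of a large
  ball is connected. Then $K_s = 0$ for $s$ near $0$ and $1$.

  The isotopy $s \mapsto \phi^{Ts} \tau^{-1} \tau_s$ is generated by
  \[ G_s \coloneqq TH + K_s \circ \phi^{-Ts}. \]
  This is a time-periodic Hamiltonian of slope $T$, with time-one map
  $\psi\tau_1$. If $z \in B$, then $\tau_1(z) \in B$ and so
  $\psi\tau_1(z) \notin B$. Outside $B$, the map $\psi\tau_1$ agrees with
  $\psi$. Therefore its only fixed point is the origin, which is
  non-degenerate. The last claim follows from \S\ref{sec:HF}.
\end{proof}

\subsection{Floer homology in every chamber}
\label{sec:all-chambers}

\subsubsection{}
\label{prop:rank-one}

\begin{proposition}
  For every $T$ which is not a period, $\HF(T) \cong \bZ$.
\end{proposition}

\begin{proof}
  Let $J$ be the chamber containing $T$, and let $p$ be a prime. For
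  large $j$, the interval $p^j J$ contains $[k, k+1]$ for some integer
  $k$. So there is $S \in J$ with $p^j S \in (k, k + 1/m)$. Since
  $p^j S$ is not a period, neither is $p^i S$ for $0 \le i \le j$.
  Applying Theorem~\ref{thm:smith} $j$ times and then
  Proposition~\ref{prop:one-orbit},
  \begin{equation} \label{eq:at-most-one}
    \dim \HF(T; \bF_p) = \dim \HF(S; \bF_p) \le \dim \HF(p^j S; \bF_p) = 1.
  \end{equation}

  A closed manifold of odd dimension has even total Betti number over
  $\bF_2$. So, by \eqref{eq:first-chamber} and
  \eqref{eq:wall-crossing}, $\dim \HF(T; \bF_2)$ is odd in every
  chamber. On the other hand, the universal coefficient theorem gives
  \[ \dim \HF(T; \bF_p) = \operatorname{rank} \HF(T) + 2 t_p, \]
  where $t_p$ is the number of cyclic $p$-primary summands of $\HF(T)$.
  Hence the rank is odd. By \eqref{eq:at-most-one}, the rank is $1$ and
  $t_p = 0$ for every $p$.
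\end{proof}

Let $\delta(T)$ be the degree in which $\HF(T)$ is non-zero.

\subsection{The strata}

\subsubsection{}
\label{sec:proof-i}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Fix a period $T$, and take $T_\pm$ as in \S\ref{sec:wall-crossing}.
  Over $\bF_2$ the local systems are trivial, so
  \eqref{eq:wall-crossing} and Proposition~\ref{prop:rank-one} give
  $\dim H_*(Y_T; \bF_2) \le 2$. Each component of $Y_T$ is a closed
  manifold of positive dimension, and contributes at least $2$. Thus
  $Y_T$ is connected and is an $\bF_2$-homology sphere. Abbreviate
  $d \coloneqq d(T)$ and $\mu \coloneqq \mu(Y_T)$.

  We claim that $Y_T$ is orientable and that its local system is
  trivial. If $d \ge 2$, both hold because $H^1(Y_T; \bF_2) = 0$. If
  $d = 1$, then $Y_T$ is a circle, and it is not bad because all
  indices have the same parity by Lemma~\ref{lem:index}.

  In particular the third term of \eqref{eq:wall-crossing} has positive
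  rank. So the map $\HF(T_-) \to \HF(T_+)$, between two copies of
  $\bZ$, is not a rational isomorphism and must vanish. We obtain short
  exact sequences
  \[ 0 \to \HF_j(T_+) \to H_{j - \mu}(Y_T; \bZ) \to \HF_{j-1}(T_-) \to 0. \]
  Hence $H_*(Y_T; \bZ) \cong \bZ^2$, which proves (i). Comparing
  degrees,
  \begin{equation} \label{eq:degrees}
    \{\mu,\; \mu + 2d - 1\} = \{\delta(T_-) + 1,\; \delta(T_+)\}.
  \end{equation}

  \subsubsection{}

  For (ii), we prove by induction on the chamber that
  \[ \delta(S) = n + 2I(S). \]
  In the first chamber this is \eqref{eq:first-chamber}. Suppose it
  holds for $S = T_-$. Then $\delta(T_-) + 1 \equiv n + 1 \bmod 2$. By
  Lemma~\ref{lem:index}, this is the parity of $\mu$ and not of
  $\mu + 2d - 1$. So \eqref{eq:degrees} forces
  \[ \mu = \delta(T_-) + 1 = n + 1 + 2\big(I(T) - d\big), \qquad \delta(T_+) = \mu + 2d - 1 = n + 2I(T). \]
  This completes the induction and proves (ii).

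  \subsubsection{}

  For (iii), the Gysin sequence shows that $Y_T/S^1$ has the rational
  homology of $\bC P^{d-1}$. By (ii), the contribution of the wall $T$
  to the exact sequence of \S\ref{sec:capacities} is therefore one copy
  of $\bQ$ in each degree
  \[ n - 1 + 2k, \qquad I(T) - d(T) < k \le I(T). \]
  All these degrees, for all $T$, have the same parity. So all
  connecting maps vanish, and all maps $\CH(S) \to \CH(\infty)$ are
  injective. Moreover, for $S$ in a chamber, $\CH_{n-1+2k}(S) \neq 0$ if
  and only if $k \le I(S)$. The formula for $c_k(W)$ follows.
\end{proof}

\section{Comparison with ellipsoids}
\label{sec:weights}

\subsection{The volume}

\subsubsection{}
\label{prop:volume}

Once all strata are known to be homology spheres, the volume is
determined by a standard argument in equivariant cohomology, cf.
\cite[Chapter III]{tD}. We include it for completeness.

\begin{proposition}
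  $\vol(Y) = \prod_w w^{-n_w}$.
\end{proposition}

\begin{proof}
  Let $Z$ be an integral homology $(2d-1)$-sphere with a locally free,
  not necessarily effective, action of $\bR/\bZ$. Let $\beta$ be an
  invariant $1$-form with value $1$ on the generating vector field, and
  set $v(Z) \coloneqq |\int_Z \beta \wedge (d\beta)^{d-1}|$. We allow
  $Z = \emptyset$, with $d = 0$ and $v(Z) = 1$.

  Let $CZ$ be the cone on $Z$. The module $H^*_{S^1}(CZ, Z; \bZ)$ is
  free over $H^*_{S^1}(\mathrm{pt}) = \bZ[u]$ on a Thom class $U_Z$ of
  degree $2d$. Write $e(Z) u^d$ for its restriction to the vertex. We
  claim that
  \begin{equation} \label{eq:volume-euler}
    |e(Z)|\, v(Z) = 1.
  \end{equation}
  This is clear for $Z = \emptyset$. Otherwise, in the Cartan model the
  equivariant form $\beta \wedge \sum_{i=0}^{d-1} u^{d-1-i} (d\beta)^i$
  on $Z$ has differential $(d\beta)^d - u^d = -u^d$. It therefore lifts
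  $u^d$ to a class in $H^{2d}_{S^1}(CZ, Z; \bR)$. Setting $u = 0$ and
  integrating over $Z$ shows that this class is $\pm v(Z) U_Z$, and
  \eqref{eq:volume-euler} follows.

  \subsubsection{}

  Let $p$ be a prime, and suppose the fixed set $Z'$ of
  $\bZ/p \subset S^1$ is empty or an integral homology sphere, of
  dimension $2d' - 1$. Then $U_Z$ restricts to $c\,u^{d-d'} U_{Z'}$ for
  an integer $c$, so $e(Z) = c\,e(Z')$. By the localization theorem for
  $\bZ/p$, restriction from $(CZ, Z)$ to $(CZ', Z')$ is an isomorphism
  in $\bZ/p$-equivariant cohomology over $\bF_p$ after inverting $u$.
  Hence $p \nmid c$. Let $Z''$ be $Z'$ with the action of the quotient
  circle $S^1/(\bZ/p)$. Passing to this circle replaces $\beta$ by
  $p\beta$, so $v(Z'') = p^{d'} v(Z')$. For the $p$-adic valuations we
  get
  \[ \val_p v(Z) = \val_p v(Z'') - d'. \]
  By Theorem~\ref{thm:main}(i), this applies successively to
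  $Y \supset Y_{1/p} \supset Y_{1/p^2} \supset \cdots$, a sequence which
  is eventually empty. Using \eqref{eq:virtual},
  \[ \val_p \vol(Y) = -\sum_{j \ge 1} d(p^{-j}) = -\sum_w n_w \val_p(w). \]
  Since $\vol(Y)$ is a positive rational number, this determines it.
\end{proof}

\subsection{Isotropy representations}

\subsubsection{}
\label{lem:sawtooth}

Let $\{x\}$ be the fractional part of $x$. Set
$\sigma(x) \coloneqq \{x\} - \frac12$ for $x \notin \bZ$, and
$\sigma(x) \coloneqq 0$ for $x \in \bZ$. The next lemma is classical;
arguments of this kind underlie the classification of terminal quotient
singularities \cite{MS}.

\begin{lemma}
  Let $f\colon \bZ/k \to \bR$ satisfy
  $\sum_c f(c)\, \sigma(jc/k) = 0$ for all $j \in \bZ/k$. Then
  $f(c) = f(-c)$ for all $c$.
\end{lemma}

\begin{proof}
  It suffices to show that
  $g(j) \coloneqq \sum_c f(c) \sin(2\pi jc/k)$ vanishes identically,
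  since $g$ is a multiple of the Fourier transform of the odd part of
  $f$. The series $\sigma(x) = -\sum_{l \ge 1} \sin(2\pi l x)/(\pi l)$
  converges for every $x$, so the hypothesis reads
  \[ \sum_{l \ge 1} \frac{g(lj)}{l} = 0 \qquad \text{for all } j. \]
  We induct on the order $k'$ of $j$ in $\bZ/k$. If $k' \le 2$, then
  $g(j) = 0$ because $g$ is odd. Otherwise, by induction,
  $l \mapsto g(lj)$ is an odd function on $\bZ/k'$ supported on the
  units. So $g(lj) = \sum_\chi g_\chi \chi(l)$, where $\chi$ runs over
  the odd Dirichlet characters modulo $k'$. For every $b$ coprime to
  $k'$, the hypothesis for $bj$ gives
  \[ \sum_\chi g_\chi\, \chi(b)\, L(1, \chi) = 0. \]
  The characters are linearly independent, and $L(1, \chi) \neq 0$ by
  Dirichlet's theorem. Hence all $g_\chi$ vanish, and so does $g(j)$.
\end{proof}

\subsubsection{}
\label{prop:odd-part}

Let $z \in Y$ have isotropy order $k$. For $c \in \bZ/k$, let
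$\nu_z(c) \ge 0$ be the multiplicity of $e^{2\pi i c/k}$ as an
eigenvalue of $d\Phi^{1/k}(z)$, and define the {\it defect}
\[ f_z(c) \coloneqq \nu_z(c) - \sum_{w \equiv c \bmod k} n_w. \]
It vanishes identically for ellipsoids.

\begin{proposition}
  The defect is even, i.e. $f_z(c) = f_z(-c)$. Moreover
  \begin{equation} \label{eq:defect-sum}
    \sum_{c :\, jc = 0} f_z(c) = 0 \qquad \text{for all } j \in \bZ/k.
  \end{equation}
\end{proposition}

\begin{proof}
  Represent $j$ by a positive integer and let $T \coloneqq j/k$, so that
  $z \in Y_T$. The eigenvalue $1$ of $d\Phi^T(z)$ has multiplicity
  $\sum_{jc = 0} \nu_z(c)$. Since $Y_T$ is connected, this equals
  $d(T)$, and \eqref{eq:defect-sum} follows from \eqref{eq:virtual}.
  Taking $j = 0$ gives $\sum_c f_z(c) = 0$.

  Comparing Lemma~\ref{lem:index} with Theorem~\ref{thm:main}(ii),
  \[ aT - \sum_{i=1}^n \theta_i(z,T) = I(T) = \sum_w n_w \lfloor wT \rfloor. \]
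  The case $T = 1$ says that $a = \sum_w w\, n_w$. Hence
  $\sum_i \theta_i(z,T) = \sum_w n_w \{wT\}$, that is,
  \[ \sum_c f_z(c) \{jc/k\} = 0. \]
  By \eqref{eq:defect-sum}, also $\sum_{jc \neq 0} f_z(c) = 0$. So we
  may replace $\{jc/k\}$ by $\sigma(jc/k)$ and apply
  Lemma~\ref{lem:sawtooth}.
\end{proof}

\subsection{Combinatorial consequences}

\subsubsection{}
\label{lem:support}

\begin{lemma}
  If $n_w \neq 0$, then $w$ is an isotropy order.
\end{lemma}

\begin{proof}
  M\"obius inversion of \eqref{eq:virtual} gives
  \[ n_w = \sum_{j \text{ squarefree}} (-1)^{\omega(j)}\, d\big(1/(wj)\big), \]
  where $\omega(j)$ is the number of prime factors of $j$. If
  $Y_{1/w}$ is empty, every term vanishes. Otherwise $Y_{1/w}$ is
  connected, so it has a principal isotropy order $w'$. This is a
  multiple of $w$, and it divides the isotropy order of every point of
  $Y_{1/w}$. Suppose $w' \neq w$, and choose a prime $p$ dividing
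  $w'/w$. If $p \nmid j$, then an isotropy order divisible by $wj$ is
  also divisible by $wp$, and hence by $wjp$. So
  $Y_{1/(wj)} = Y_{1/(wjp)}$, and the terms cancel in pairs.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid}]
  The volume formula is Proposition~\ref{prop:volume}. Let $z$ be a
  point with the largest isotropy order $m$. By
  Lemma~\ref{lem:support}, $n_w = 0$ for $w > m$. So, identifying
  $\bZ/m$ with $\{1, \ldots, m\}$,
  \[ f_z(w) = \nu_z(w) - n_w. \]
  The cases $j = 1, 2$ of \eqref{eq:defect-sum} give $f_z(m) = 0$ and,
  if $m$ is even, $f_z(m/2) = 0$. For any other $w$, the hypothesis and
  Lemma~\ref{lem:support} imply that $n_w = 0$ or $n_{m-w} = 0$. Since
  $\nu_z \ge 0$ and $f_z$ is even, it follows that
  $f_z(w) = f_z(m-w) \ge 0$. But $\sum_w f_z(w) = 0$. Hence $f_z = 0$,
  and $n_w = \nu_z(w) \ge 0$.

  Take the ellipsoid in which each weight $w$ occurs $n_w$ times. By
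  \eqref{eq:virtual}, it has the same function $d(T)$ as $Y$. By
  Theorem~\ref{thm:main} and Proposition~\ref{prop:volume}, this
  function determines the indices, capacities and volume.
\end{proof}

Since $T_{\min} = 1/m$, this also gives
$\vol(Y) = \prod_w w^{-n_w} \ge T_{\min}^n$. Equality means that
$n_m = n$, so that $Y_{1/m} = Y$ and $m = 1$.

\subsubsection{}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo-free}]
  Let $m_1, \ldots, m_r \ge 2$ be the orders of the exceptional orbits.
  For $k > 1$, the stratum $Y_{1/k}$ is a union of exceptional orbits,
  so by Theorem~\ref{thm:main}(i) it is empty or a single circle. Hence
  the $m_i$ are pairwise coprime, and in particular at most one is
  even. By \eqref{eq:virtual}, the virtual multiplicities are
  \[ n_{m_1} = \cdots = n_{m_r} = 1, \qquad n_1 = n - r, \]
  and $n_w = 0$ otherwise.

  Suppose $r > n$. Let $k$ be the largest odd $m_i$, and let $z$ lie on
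  the corresponding orbit. On functions $\bZ/k \to \bR$, consider the
  seminorm
  \[ \|f\| \coloneqq \sum_{c=1}^{(k-1)/2} |f(c) - f(-c)|. \]
  It vanishes on even functions. Writing $[c]$ for the indicator
  function of the residue class of $c$, we have $\|[c]\| \le 1$ and
  $\|[0]\| = 0$. Since $\nu_z(0) = 1$,
  Proposition~\ref{prop:odd-part} gives
  \begin{equation} \label{eq:seminorm}
    \Big\| \sum_{i=1}^r [m_i] - (r - n)[1] \Big\| = \|\nu_z\| \le n - 1.
  \end{equation}
  Let $s \in \{r-1, r\}$ be the number of odd $m_i$. The $s - 1$ odd
  orders other than $k$, together with $1$, are distinct odd integers in
  $(0, k)$. No two of them add up to the odd number $k$, so they lie in
  distinct classes $\{\pm c\}$. If we omit the even order, the left hand
  side of \eqref{eq:seminorm} is therefore $(s - 1) + (r - n)$.

  If $s = r$, we get $2r - n - 1 \le n - 1$, contradicting $r > n$. If
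  $s = r - 1$, restoring the even order lowers the seminorm by at most
  $1$. Then $2r - n - 3 \le n - 1$, that is, $r \le n + 1$.
\end{proof}

\subsubsection{}
\label{rem:limits}

\begin{remark}
  Proposition~\ref{prop:odd-part} alone cannot improve the bound to
  $r \le n$. Take $n = 3$ and the orders $2, 3, 5, 7$, so that
  $n_1 = -1$, with the respective isotropy weights
  \[ (0,1,1), \qquad (0,2,2), \qquad (0,2,4), \qquad (0,3,6). \]
  The first two defects vanish. The last two are
  $[1] + [4] - [2] - [3]$ and $[1] + [6] - [2] - [5]$, which are even
  and satisfy \eqref{eq:defect-sum}. We do not claim that these data
  come from a flow. They show that excluding negative virtual
  multiplicities in general requires information about the even part of
  the isotropy representations.
\end{remark}

\phantomsection
\end{document}
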